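# Finite-time blow-up for the two-dimensional Hookean dumbbell model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes–Fokker–Planck system for Hookean dumbbells forms singularities in finite time on the two-dimensional torus. This holds for every viscosity, relaxation rate and coupling strength, with no forcing and with the fluid initially at rest. The initial polymer distribution is nonnegative and equals the uniform equilibrium outside an arbitrarily small disc. Its concentration and stress lie in $H^{1+\alpha}\subset C^\alpha$ for some $\alpha>0$. They are smooth and positive except at one point, where they vanish. The solution is strong and unique up to a time $T$, and its stress grows like $(T-t)^{-1}$. As a consequence, the stress in the two-dimensional FENE model has no a priori bound that is uniform in the extensibility.

## 1. Introduction

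A dilute polymer solution is described by a velocity $u(t,x)$ and a density $f(t,x,m)\ge0$ of dumbbells with end-to-end vector $m$. With $D_t=\partial_t+u\cdot\nabla$ and $(\nabla u)_{ij}=\partial_ju_i$, the equations are

$$
\begin{aligned}
&D_tu-\nu\Delta u+\nabla p=\gamma\operatorname{div}\tau,\qquad \operatorname{div}u=0,\qquad \tau=\int m\otimes\nabla\Psi\,f\,dm,\\
&D_tf+\operatorname{div}_m(\nabla u\,m\,f)=\tfrac a2\operatorname{div}_m(\nabla_mf+f\nabla\Psi).
\end{aligned}\tag{1.1}
$$

The two standard potentials are the FENE potential $\Psi_b=-\frac b2\log(1-|m|^2/b)$ and its limit, the Hookean potential $\Psi_\infty=|m|^2/2$. In the Hookean case, the concentration $\rho=\int f\,dm$ and the stress $\tau=A=\int m\otimes m\,f\,dm$ solve the Oldroyd-B system with transported concentration:

$$
\begin{aligned}
&D_tu-\nu\Delta u+\nabla p=\gamma\operatorname{div}A,\qquad\operatorname{div}u=0,\\
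&D_tA=\nabla u\,A+A\nabla u^{T}-a(A-\rho I),\qquad D_t\rho=0 .
\end{aligned}\tag{1.2}
$$

Liu and Shin [16] proved global well-posedness of the FENE Fokker–Planck equation for a given smooth velocity, as a step towards the coupled problem. The central question is whether the coupled system is globally well posed. It is sharpest in two dimensions, where the solvent alone is globally regular, so that any singularity must be caused by the polymers.

### Previous results

* Local strong solutions go back to Guillopé–Saut [12] and Renardy [20]. Local well-posedness for Oldroyd-B holds for stresses in $W^{1,q}$ [11], in $H^s$ with $s>d/2$ [1], and in Hölder spaces [2, 4].
* Small data give global solutions [1, 12]. Constantin and Sun [6] proved this in $C^\alpha$ for the creeping-flow version of (1.2).
* Large-data global regularity in two dimensions is known for (1.2) with added stress diffusion (Constantin–Kliegl [3]), for rigid rods [5], and for the co-rotational FENE model [15, 17].
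* Masmoudi [18] constructed global weak solutions for the full FENE model.
* For large solutions of the non-diffusive Oldroyd-B system there are continuation criteria [1, 14, 19], blow-up for a one-dimensional model [6], and numerical evidence of singular structures [21].

To my knowledge, no finite-time singularity was known for (1.1) or (1.2) in two dimensions, in any class where the problem is locally well posed.

### Results

A *bounded-stress solution* of (1.2) on $[0,T']$ is a distributional solution with $u\in L^\infty_tL^2\cap L^2_tH^1$ and $\rho,A\in L^\infty_{t,x}$.

**Theorem 1.** *Let $\nu,\gamma,T,\varepsilon>0$ and $a\ge0$. There are $\alpha\in(0,1)$ and data*
$$u^{\rm in}=0,\qquad \rho^{\rm in},A^{\rm in}\in H^{1+\alpha}(\mathbb T^2)\cap C^\infty(\mathbb T^2\setminus\{0\})$$
*with the following properties.*

1. *For $x\neq0$ we have $0<\rho^{\rm in}\le1+\varepsilon$ and $0\le A^{\rm in}-\rho^{\rm in}I\le\varepsilon I$. Both $\rho^{\rm in}$ and $A^{\rm in}$ vanish at $0$, and $(\rho^{\rm in},A^{\rm in})=(1,I)$ for $|x|\ge\varepsilon$.*

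2. *System (1.2) has a solution on $[0,T)$ such that, for every $T'<T$ and for $q=2/(1-\alpha)$,*
$$u\in L^\infty(0,T';C^{1,\alpha})\cap L^q(0,T';W^{2,q}),\qquad \rho,A\in L^\infty(0,T';W^{1,q}).$$
*It is the only bounded-stress solution on $[0,T']$ with these data.*

3. *The solution blows up at time $T$. There are $c,C>0$ such that, for all $t<T$,*
$$\frac c{T-t}\le\|A(t)\|_\infty\le\frac C{T-t},\qquad \|\nabla u(t)\|_\infty\le\frac C{T-t},$$
$$\int_0^t\partial_1u_1(s,0)\,ds\ge4\log\frac T{T-t}-1 .$$

4. *Let $f$ be $\rho$ times the centred Gaussian density in $m$ with covariance $A/\rho$. Then $(u,f)$ solves the Hookean system (1.1), with stress $A$.*

In particular, no solution with $\rho$ and $A$ bounded in $C^\alpha$, $W^{1,q}$ or $H^{1+\alpha}$ exists on $[0,T]$.

For $a=0$ the concentration decouples, and the theorem gives blow-up for the usual undamped Oldroyd-B system. Taking the solution independent of $x_3$, with $u_3=A_{13}=A_{23}=0$ and $A_{33}=\rho$, gives blow-up from $C^\alpha$ data on $\mathbb T^3$.

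For the next statement, a weak solution of (1.1) has $u\in L^\infty_tL^2\cap L^2_tH^1$, $f\geq 0$ and bounded concentration. For finite $b$ we impose the no-flux condition by allowing test functions that are smooth up to $|m|=\sqrt b$. See [16] for its relation to the sharp Dirichlet condition.

**Corollary 2.** *Let $a>0$ and $b_j\to\infty$, where $b_j=\infty$ is allowed. Let $(u^j,f^j)$ be weak solutions of (1.1) on $[0,T)$ with potential $\Psi_{b_j}$ and $u^j(0)=0$. Suppose that $\int(1+|m|^4)f^j(0)\,dm$ is uniformly bounded, and that the zeroth and second moments of $f^j(0)$ converge in $L^2$ to $(\rho^{\rm in},A^{\rm in})$. Then*
$$\|\tau^j\|_{L^\infty((0,T)\times\mathbb T^2)}\to\infty .$$

The data in Corollary 2 can be smooth with strictly positive concentration.

Theorem 1 itself uses both the smallness of $\alpha$ and the vanishing of the concentration at one point. It does not decide blow-up for $C^\infty$ data, for $\rho\equiv1$ with $a>0$, or for FENE with fixed $b$.

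### Idea of the proof

Two clouds of polymer on the $x_1$-axis, one on each side of the origin, pull on the fluid and create a hyperbolic strain between them. If the clouds are stretched by a factor $e^l$, their stress grows by $e^{2l}$ and their distance from the origin grows by $e^l$. The relevant Stokes kernel has degree $-2$. So the strain they create *stays essentially constant* as they are stretched.

We use infinitely many nested pairs of clouds. The $n$-th pair starts very thin and very dilute, and the larger pairs stretch it. At a time $t_n$ it reaches a standard shape, and from then on it adds a strain of size $\delta/(T-t_n)$. These contributions sum to about $K/(T-t)$ with $K$ large, while the self-interaction of each pair is $O(\delta)$. A fixed-point argument selects the data and the solution together.

Using low Hölder regularity to make the strain from larger scales dominant is an idea of Elgindi [10] for the Euler equations, related to the key lemma of Kiselev–Šverák [13]. Using infinitely many nested pieces at a hyperbolic point is an idea of Córdoba, Martínez-Zoroa and Zheng [7].

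Beyond elementary analysis, the proof uses the classical bounds on the Oseen kernel, maximal $L^q$ regularity for the heat equation, the Schauder–Tychonoff theorem, and the renormalization theorem of [8].

## 2. The Stokes operator

Rescale time by $T$ and length by $\sqrt{\nu T}$, and multiply $(\rho,A)$ by $\bar\rho=\gamma T/\nu$. Then $\nu=\gamma=T=1$ and the uniform state is $(\bar\rho,\bar\rho I)$. The period of the torus and the value of $a$ change. Put
$$\Lambda=7e^a,\qquad P=3\Lambda,\qquad\beta=\frac1{6P},\qquad J=\operatorname{diag}(1,-1).$$

The letter $C$ denotes constants depending only on $a$, $\bar\rho$, the period and the fixed profiles chosen below. On the torus, $|x|$ is the distance to $0$. Matrices carry the operator norm.

With $\mathbb P$ the Leray projection, define
$$\mathcal SG(t)=\int_0^te^{s\Delta}\,\mathbb P\operatorname{div}G(t-s)\,ds=\int_0^tk_s*G(t-s)\,ds .$$
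The convolution is over $\mathbb R^2$, with $G$ extended periodically. The kernel $k_s$ consists of first derivatives of the Oseen kernel, so
$$|\nabla^jk_s(z)|\le C(|z|+\sqrt s)^{-3-j},\qquad\int\nabla^jk_s=0\qquad(j=0,1,2).$$
Hence $\|\nabla^jk_s\|_{L^1}\le Cs^{-(1+j)/2}$, and
$$\mathcal S:C([0,1]\times\mathbb T^2)\to C([0,1];C^\beta)\quad\text{is bounded.}\tag{2.1}$$
For a time-independent field $G$, define the strain functional
$$\mathcal LG=\int_0^1\partial_1(k_s*G)_1(0)\,ds .$$

For $0<r\le1$, let $\|G\|_r$ be the least constant such that, for all $x,x'$,
$$|G(x)|\le\|G\|_r\frac{r^\beta}{(r+|x|)^\beta},\qquad|G(x)-G(x')|\le\|G\|_r\frac{r^\beta|x-x'|^\beta}{(r+\min(|x|,|x'|))^{2\beta}} .$$
Note that $\|G\|_r\le Cr^{-\beta}\|G\|_{C^\beta}$, and that $\|G\|_{C^\alpha}\le Cr^{-\alpha}\|G\|_r$ for $\alpha\le\beta$.

**Lemma 3.** *There is a constant $C_0$, independent of $r$, such that $|\mathcal LG|\le C_0\|G\|_r$. Moreover, if $G$ is continuous and $\|G(s)\|_r\le1$ for $s\le t\le1$, then*
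$$\|\nabla\mathcal SG(t)\|_r\le C_0,\qquad\|\mathcal SG(t)\|_{C^\beta}\le C_0r^\beta,\tag{2.2}$$
$$\Big|\int_0^t\big[\partial_1(\mathcal SG)_1(s,0)-\mathcal LG(s)\big]ds\Big|\le C_0r^\beta.\tag{2.3}$$

*Proof.* Let $\|G\|_r\le1$, $R=r+|x|$ and $s\le1$. We claim that
$$|\nabla^jk_s*G(x)|\le Cs^{-(1+j)/2}\frac{(r\sqrt s)^\beta}{(R+\sqrt s)^{2\beta}}\qquad(j=0,1,2).\tag{2.4}$$
The average of $|\cdot|^{-\beta}$ over any disc of radius $h\le C$ is at most $Ch^{-\beta}$. Therefore
$$\int(|z|+h)^{-3-j}|G(x-z)|\,dz\le Cr^\beta h^{-1-j-\beta}.$$
If $\sqrt s\ge R$, taking $h=\sqrt s$ proves (2.4).

If $\sqrt s<R$, subtract $G(x)$ inside the convolution. For $|z|\le R/2$ we have $|G(x-z)-G(x)|\le Cr^\beta|z|^\beta R^{-2\beta}$. This region contributes at most $Cr^\beta R^{-2\beta}s^{(\beta-1-j)/2}$. The region $|z|>R/2$ contributes at most $Cr^\beta R^{-1-j-\beta}$, which is no larger. This proves (2.4).

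Integrating (2.4) with $j=1$ over $s$ gives $Cr^\beta R^{-\beta}$. This bounds $\mathcal LG$ and $|\nabla\mathcal SG|$.

For the Hölder bound, let $|x|\le|x'|$ and $h=|x-x'|$. If $h\ge R/2$, the pointwise bound suffices. Otherwise use $j=1$ for $s\le h^2$, and use $j=2$ with the mean value theorem for $s>h^2$. Each part gives $Cr^\beta h^\beta R^{-2\beta}$.

Interpolating between $j=0$ and $j=1$ gives $\|k_s*G\|_{C^\beta}\le Cr^\beta s^{-1/2-\beta}$, which is integrable. This completes (2.2). By Fubini's theorem, the left side of (2.3) equals
$$\Big|\int_0^t\!\int_{t-t'}^1\partial_1(k_s*G(t'))_1(0)\,ds\,dt'\Big|\le\int_0^1s\cdot Cr^\beta s^{-1-\beta/2}\,ds\le Cr^\beta.\qquad\square$$

By (2.4) and dominated convergence, $\nabla\mathcal SG$ is continuous in $(t,x)$. Likewise $\mathcal L$ is continuous under uniform convergence on $\|\cdot\|_r$-bounded sets.

Let $\mathsf U_{ij}=\frac1{4\pi}(-\delta_{ij}\log|x|+x_ix_j/|x|^2)$ be the Stokeslet, and put $W_{jk}=\partial_1\partial_k\mathsf U_{1j}$. The kernel $W$ is even and homogeneous of degree $-2$. Direct differentiation gives, in polar coordinates,
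$$W_{11}(x)=\frac{\cos4\theta}{4\pi|x|^2}=\frac{\cos4\theta\,\cos^2\theta}{4\pi x_1^2}.$$
Away from $0$, the kernel $\int_0^\infty\nabla k_s\,ds$ is the second derivative of the Stokeslet. The times $s>1$ and the periodic copies contribute bounded kernels. So if $G$ is supported in a small disc about $0$ and vanishes near $0$, then
$$\mathcal LG=\int W:G\,dx+O(\|G\|_{L^1}).\tag{2.5}$$

Fix a smooth $\phi\ge0$ that is even in each variable, is supported in $\{1\le|z_1|\le2,\ |z_2|\le\frac18\}$, and satisfies $\int\phi/(4\pi z_1^2)\,dz=6e^a$. When $|\tan\theta|\le\frac18$ we have $\frac56\le\cos4\theta\cos^2\theta\le1$. This gives the constant-strain property:
$$5\le e^{-at}e^{2l}\int W_{11}(e^{lJ}z)\,\phi(z)\,dz\le6e^a\qquad\text{for all }l\ge0,\ t\in[0,1].\tag{2.6}$$

Fix also smooth radial functions $\chi,\zeta$ with values in $[0,1]$ such that:

* $\chi=1$ for $1\le|z|\le3$, and $\chi$ is supported in $\frac12\le|z|\le4$;
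* $\zeta=0$ for $|z|\le\frac12$, and $\zeta=1$ for $|z|\ge1$.

Let $\eta_h$ be a standard radial mollifier of radius $h$.

## 3. A convex set of stresses

**Order of constants.** Two constants $C_1,\omega\ge1$ are chosen in Section 5. They need only exceed certain constants of type $C$, which do not depend on them. Set
$$K=\max(4,3C_0C_1),\qquad C_2=C_1e^{3PK}.$$
The symbol $C_*$ denotes constants that may also depend on $C_1,\omega,K$.

Next choose a large integer $N$, so that $\delta=K/N$ is small. Finally choose $r_0$ small, depending on $\delta$. The constants $C$ and $C_*$ never depend on $\delta$, $r_0$ or the index $n$ below. In particular, we may assume that $C_*\delta$ is small and that $C_*r_0^\beta\le\delta$.

**Scales.** For $n\ge0$ define
$$r_n=2^{-n}r_0,\qquad\sigma_n=e^{-(n-N)_+/N},\qquad t_n=1-\sigma_n,\qquad M_n=\frac\delta{\sigma_n},$$
$$\Theta_n(t)=\max\Big(1,\frac{1-t}{\sigma_n}\Big)^K,\qquad\mu_n(t)=\frac{M_n}{\Theta_n(t)} .$$
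Each $\mu_n$ is nondecreasing, and $\mu_0=\delta$. Directly from the definitions and $K\ge4$,
$$\sigma_n^{-K}\le e^{\delta n},\qquad e^{-\delta}\le\frac{\mu_{n+1}}{\mu_n}\le e^\delta,\qquad\int_0^1\mu_n\Theta_n^{1/2}dt\le2\delta.\tag{3.1}$$
For small $\delta$ it follows that
$$\sum_k2^{-\beta|k-n|}\mu_k\le C\mu_n,\qquad\sum_kM_kr_k^\beta\le C\delta r_0^\beta.\tag{3.2}$$

Call $n$ *active* at time $t<1$ if $t_n\le t$. The last active index $\bar n=\bar n(t)$ satisfies $\bar n\ge N$ and $1-t\le\sigma_{\bar n}\le2(1-t)$. Comparing sums with integrals gives
$$\sum_{k\le n}M_k\le\frac{2K}{\sigma_n}\quad(n\ge0),\qquad\sum_{k\le n}M_k\ge\frac K{\sigma_n}\quad(n\ge N),\tag{3.3}$$
$$\sum_{k>\bar n}\mu_k(t)=\frac\delta{1-t}\sum_{k>\bar n}\Big(\frac{\sigma_k}{1-t}\Big)^{K-1}\le\frac\delta{1-t}\Big(1+\frac N{K-1}\Big)\le\frac3{1-t}.\tag{3.4}$$
The active sum grows with $K$, while the inactive sum does not.

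**The set $\mathcal X$.** Consider sequences $(B,A_0,A_1,\dots)$ of continuous symmetric matrix fields on $[0,1]\times\mathbb T^2$. We require each field $G$ to satisfy $G(t,\mathsf Rx)=\mathsf RG(t,x)\mathsf R$ for all $\mathsf R=\operatorname{diag}(\pm1,\pm1)$. With componentwise uniform convergence, these sequences form a Fréchet space. Let $\mathcal X$ be the subset defined by
$$\|B(t)\|_{r_0}\le C_2\delta e^{\omega t},\tag{X1}$$
$$\|A_n(t)\|_{r_n}\le C_1\mu_n(t)\qquad\text{for }t<t_n,\tag{X2}$$
$$\|A_n(t)\|_{r_n}\le C_2M_n,\qquad4M_n\le\mathcal LA_n(t)\le\Lambda M_n\qquad\text{for }t\ge t_n.\tag{X3}$$

The set $\mathcal X$ is closed and convex. If $C_1\ge C$, then by (2.5) and (2.6) it contains the element
$$B=0,\qquad A_n=e^{-a}\mu_n(t)\,\phi(x/r_n)\,e_1\otimes e_1 .$$

## 4. The velocity generated by an element of $\mathcal X$

Fix an element of $\mathcal X$, and put $v_n=\mathcal SA_n$. By (2.2) and (3.2), the field $\bar u=\mathcal SB+\sum v_n$ has norm at most $C_*r_0^\beta$ in $C([0,1];C^\beta)$. By (2.1) and the contraction principle, the equation
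$$u=\bar u-\mathcal S(u\otimes u)\tag{4.1}$$
has a unique small solution in that space. Its norm is at most $C_*r_0^\beta$.

The solution $u$ depends continuously on the element of $\mathcal X$. Indeed, each $v_n$ does, and the tails of the series are uniformly small. It is divergence free and commutes with the reflections, so $u(t,0)=0$.

Write $u=w+\sum v_n$, where $w=\mathcal S(B-u\otimes u)$. Since $\|u\otimes u\|_{r_0}\le C_*r_0^\beta\le\delta$, Lemma 3 gives
$$\|\nabla w(t)\|_{r_0}\le2C_0C_2\delta e^{\omega t},\qquad\|\nabla v_n(t)\|_{r_n}\le C_0C_2\mu_n(t).\tag{4.2}$$
By (3.3) and (3.4), $\nabla u$ is continuous for $t<1$, and
$$\|\nabla u(t)\|_\infty\le\frac{C_*}{1-t}.\tag{4.3}$$
So $u$ has an area-preserving $C^1$ flow $X_t$ for $0\le t<1$.

Summing (4.2) with (3.2) gives, away from the origin,
$$
\begin{aligned}
|\nabla u(t,x)|&\le CC_2\delta e^{\omega t}\,\frac{r_0^\beta}{|x|^\beta},\\
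|\nabla u(t,x)-\nabla u(t,x')|&\le CC_2\delta e^{\omega t}\,\frac{r_0^\beta|x-x'|^\beta}{\min(|x|,|x'|)^{2\beta}} .
\end{aligned}\tag{4.4}
$$

By symmetry and incompressibility,
$$\nabla\Big(w+\sum_{k\le n}v_k\Big)(t,0)=S_n(t)J$$
for a scalar $S_n(t)$. This is the strain seen at scale $r_n$.

Now split the series for $\nabla u$ at $k=n$. In the denominators defining $\|\cdot\|_{r_k}$, use $r_k+|x|\ge r_k$ for $w$ and for $k\le n$, and use $r_k+|x|\ge|x|$ for $k>n$. Then (3.2) gives
$$|\nabla u(t,x)-S_n(t)J|\le C_*\mu_n(t)\Big[\Big(\frac{|x|}{r_n}\Big)^\beta+\Big(\frac{r_n}{|x|}\Big)^\beta\Big],\tag{4.5}$$
$$|\nabla u(t,x)-\nabla u(t,x')|\le C_*\mu_n(t)\Big(\frac{|x-x'|}{r_n}\Big)^\beta\Big[1+\Big(\frac{r_n}{\min(|x|,|x'|)}\Big)^{2\beta}\Big].\tag{4.6}$$

Define
$$\ell_n(t)=\sum_{k\le n}\int_{t_n}^t\mathcal LA_k(s)\,ds,\qquad\lambda_n=e^{-\ell_n(0)} .$$
By (2.3), (3.2) and (4.2), for all $s,t$,
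$$\Big|\int_s^tS_n-\big(\ell_n(t)-\ell_n(s)\big)\Big|\le C_*\delta.\tag{4.7}$$

**Lemma 4.** *The function $\ell_n$ is increasing. For $t<t_n$,*
$$\frac K{1-t}\le\ell_n'(t)\le\frac{PK}{1-t},\qquad\text{and hence}\qquad\Theta_n\le e^{-\ell_n}\le\Theta_n^P.$$
*For $t\ge t_n$ we have $0\le\ell_n\le PK$. In particular $\lambda_n\ge\sigma_n^{-K}$.*

*Proof.* Let $t<t_n$. By (X3) and (3.3), the active indices contribute between $2K/(1-t)$ and $2\Lambda K/(1-t)$ to $\ell_n'$. By (X2) and (3.4), the inactive indices contribute at most $3C_0C_1/(1-t)\le K/(1-t)$ in absolute value.

For $t\ge t_n$, all $k\le n$ are active. So $0<\ell_n'\le2\Lambda K/\sigma_n$ on an interval of length $\sigma_n$. $\square$

## 5. The stresses transported by this velocity

We now construct a new element $(\tilde B,\tilde A_0,\tilde A_1,\dots)$ of $\mathcal X$. We work on $t<1$; the extension to $t=1$ is made in Section 6.

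We use the inequality
$$\int_0^1|sx+(1-s)x'|^{-\beta}ds\le C\max(|x|,|x'|)^{-\beta}.\tag{5.1}$$
It follows from $|sx+(1-s)x'|\ge\big|s|x|-(1-s)|x'|\big|$. It also holds along minimizing segments of the torus, by summing over the nearby lattice points.

### 5.1. Trajectories at scale $r_n$

Fix $n$ and write $\ell=\ell_n$. Put $\Gamma(t)=20e^{|\ell(t)|}$. Lemma 4 gives $\Gamma\le C_*\Theta_n^P$. Since $3P\beta=\frac12$, (3.1) gives
$$\int_0^1\mu_n\Gamma^{3\beta}dt\le C_*\delta,\qquad r_n\Gamma\le C_*r_n^{1/2}.\tag{5.2}$$
By the second bound, the trajectories in this subsection stay in a small Euclidean disc.

We first record a fact about linear equations. Suppose that $\int|E|\,dt\le C_*\delta$ on some interval, and let $\Phi(t,s)$ be the propagator of $\dot\xi=(S_nJ+E)\xi$. Then, for both orders of $s$ and $t$,
$$\big|\Phi(t,s)-e^{(\ell(t)-\ell(s))J}\big|\le C_*\delta\,e^{|\ell(t)-\ell(s)|},\qquad|\Phi(t,s)|\le2e^{|\ell(t)-\ell(s)|}.\tag{5.3}$$
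For $E=0$ this follows from (4.7). In general, write Duhamel's formula and divide by $e^{|\ell(t)-\ell(s)|}$. These weights multiply over consecutive intervals because $\ell$ is monotone. Gronwall's inequality then gives (5.3).

Let $\Omega=\{\frac14\le|z|\le5\}$. For $z\in\Omega\cup\{0\}$, let $x_z(t)$ be the trajectory with $x_z(t_n)=r_nz$. For $z\in\Omega$, let $F_z(t,s)$ be the propagator of $\dot\xi=\nabla u(t,x_z(t))\xi$. For $s\le t$ put
$$\hat F_z(t,s)=e^{\ell(s)-\ell(t)}F_z(t,s).$$

**Lemma 5.** *For $z,z'\in\Omega\cup\{0\}$,*
$$\tfrac12e^{-|\ell(t)|}|z-z'|\le\frac{|x_z(t)-x_{z'}(t)|}{r_n}\le2e^{|\ell(t)|}|z-z'|,\tag{5.4}$$
$$|x_z(t)/r_n-e^{\ell(t)J}z|\le C_*\delta\qquad\text{for }t\ge t_n.\tag{5.5}$$
*For $z,z'\in\Omega$ and $s\le t$,*
$$|\hat F_z|\le2,\qquad|\hat F_ze_1-e_1|\le C_*\delta,\qquad|\hat F_z-\hat F_{z'}|\le C_*\delta|z-z'|^\beta.\tag{5.6}$$

*Proof.* Let $z\in\Omega$. Consider the maximal interval containing $t_n$ on which
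$$\Gamma^{-1}\le|x_z|/r_n\le\Gamma .$$
On it, $\dot x_z=(S_nJ+E)x_z$ with $E=\int_0^1\nabla u(t,sx_z)\,ds-S_nJ$. By (4.5) and (5.1), $|E|\le C_*\mu_n\Gamma^\beta$. So (5.2) and (5.3), applied in both time directions, give
$$\tfrac18e^{-|\ell|}\le|x_z|/r_n\le10e^{|\ell|}.$$
This is strictly stronger than the assumed bound. Hence the interval is all of $[0,1)$.

The difference $x_z-x_{z'}$ solves an equation of the same form, with $\nabla u$ averaged over the segment joining the two points. By (4.5) and (5.1), $E$ obeys the same bound. Thus (5.3) gives (5.4). It also gives (5.5), since $0\le\ell\le PK$ for $t\ge t_n$.

By (4.5), estimate (5.3) applies to $F_z$ as well. This gives the first two bounds in (5.6). Finally, Duhamel's formula, (4.6) and (5.4) give
$$|\hat F_z-\hat F_{z'}|\le4\int_0^1|\nabla u(t,x_z)-\nabla u(t,x_{z'})|\,dt\le C_*|z-z'|^\beta\int_0^1\mu_n\Gamma^{3\beta}dt .$$
Now apply (5.2). $\square$

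### 5.2. The $n$-th cloud

Put $\phi^\delta=\phi+\delta\chi$ and $Q=\operatorname{diag}(1/\delta,1)$. Define the smooth nonnegative functions
$$\phi_n=\eta_{r_n^2}*\big[\phi^\delta(X_{t_n}(\cdot)/r_n)\big],\qquad\rho_n^{\rm in}=\delta M_n\lambda_n^{-2}\phi_n.\tag{5.7}$$
Let $(\rho_n,\tilde A_n)$ solve the two transport equations in (1.2), with velocity $u$ and data $(\rho_n^{\rm in},\rho_n^{\rm in}Q)$.

The shape of the cloud at time $t_n$ is $\tilde\phi_n(z)=\phi_n(X_{t_n}^{-1}(r_nz))$. By (4.3) and (3.1),
$$\operatorname{Lip}X_{t_n}^{\pm1}\le\sigma_n^{-C_*}\le r_n^{-1/4}.$$
Hence $\|\tilde\phi_n-\phi^\delta\|_\infty\le Cr_n^{3/4}$ and $\operatorname{Lip}\tilde\phi_n\le Cr_n^{-1/2}$. Interpolation gives
$$\|\tilde\phi_n-\phi\|_{C^\beta}\le C\delta.\tag{5.8}$$
The support of $\tilde\phi_n$ lies within distance $r_n^{3/4}$ of the support of $\phi^\delta$. It therefore lies in the interior of $\Omega$.

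Solving the stress equation along trajectories gives
$$\tilde A_n(t,x_z(t))=M_ne^{2\ell(t)}\,\tilde\phi_n(z)\,H(t,z),\tag{5.9}$$
where
$$
\begin{aligned}
H(t,z)={}&e^{-at}\hat F_z(t,0)\operatorname{diag}(1,\delta)\hat F_z(t,0)^T\\
&+a\delta\int_0^te^{-a(t-s)}e^{2(\ell(0)-\ell(s))}\hat F_z(t,s)\hat F_z(t,s)^Tds .
\end{aligned}
$$
By (5.6) and the monotonicity of $\ell$,
$$|H-e^{-at}e_1\otimes e_1|\le C_*\delta,\qquad|H(t,z)-H(t,z')|\le C_*\delta|z-z'|^\beta.\tag{5.10}$$
Once $C_*\delta\le1$, we therefore have $\|\tilde\phi_nH\|_{C^\beta(\Omega)}\le C$. This constant is independent of $C_1$, $\omega$ and $K$.

**The norm bounds.** By (5.4), $\tilde A_n(t)$ is supported in $|x|\le10e^{|\ell|}r_n$. Its Hölder seminorm on the image of $\Omega$ is at most $CM_ne^{2\ell+\beta|\ell|}r_n^{-\beta}$. The same bound holds globally, because $\tilde A_n$ vanishes on the boundary of that image and outside it. Inserting the weights gives
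$$\|\tilde A_n(t)\|_{r_n}\le CM_ne^{2\ell+3\beta|\ell|}.$$

Choose $C_1$ at least as large as this $C$. For $t<t_n$, Lemma 4 bounds the right side by $C_1M_ne^{\ell}\le C_1\mu_n$. For $t\ge t_n$, it is at most $C_1e^{3PK}M_n=C_2M_n$. These are the norm bounds in (X2) and (X3).

**The strain bounds.** Let $t\ge t_n$. In (2.5), substitute $x=x_z(t)$, so that $dx=r_n^2dz$. The points $x_z(t)/r_n$ lie in a fixed annulus depending only on $P$ and $K$, where $W$ is smooth. So (5.5) and (5.8)–(5.10) give
$$\Big|\frac{\mathcal L\tilde A_n(t)}{M_n}-e^{-at}e^{2\ell(t)}\int W_{11}(e^{\ell(t)J}z)\,\phi(z)\,dz\Big|\le C_*(\delta+r_n^2)\le1 .$$
By (2.6), $4M_n\le\mathcal L\tilde A_n(t)\le\Lambda M_n$. Thus $\tilde A_n$ satisfies (X2) and (X3).

### 5.3. The surrounding polymer

Let $(\rho_{\rm out},A_{\rm out})$ solve the transport equations with data $\bar\rho\,\zeta(\cdot/r_0)\,(1,I)$. Put $\tilde B=A_{\rm out}-\rho_{\rm out}I$. With $\kappa=\nabla u(t,X_ty)$, we have
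$$\tilde B(t,X_ty)=\bar\rho\,\zeta(y/r_0)V(t,y),\qquad\dot V=\kappa V+V\kappa^T-aV+\kappa+\kappa^T,\qquad V(0)=0 .$$

Let $|y|\ge r_0/4$, and let $y'$ be arbitrary. As long as $|X_ty|\ge r_0/8$, (4.4) and (5.1) bound the logarithmic derivative of $|X_ty-X_ty'|$ by $C_*\delta$. Taking $y'=0$ shows that this condition persists for all $t<1$. So the flow changes all such distances by a factor of at most $2$. It follows also that $r_0+|X_ty'|$ is comparable to $r_0+|y'|$ for every $y'$.

Put $\epsilon(t)=\int_0^tC_2\delta e^{\omega s}ds$, which is small. For $|y|,|y'|\ge r_0/4$, (4.4) and Gronwall's inequality give
$$|V(t,y)|\le C\epsilon(t)\frac{r_0^\beta}{|y|^\beta},\qquad|V(t,y)-V(t,y')|\le C\epsilon(t)\frac{r_0^\beta|y-y'|^\beta}{\min(|y|,|y'|)^{2\beta}} .$$
The increment of $\zeta(\cdot/r_0)$ is at most $C(|y-y'|/r_0)^\beta$, and it vanishes when $\min(|y|,|y'|)\ge r_0$. Multiplying by this cutoff and composing with the flow, we obtain
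$$\|\tilde B(t)\|_{r_0}\le C\epsilon(t)\le\frac C\omega\,C_2\delta e^{\omega t}.$$
Choose $\omega\ge C$. Then $\tilde B$ satisfies (X1).

## 6. The fixed point

Each field $\tilde B$, $\tilde A_n$ has the required reflection symmetry. For each of them, the following hold uniformly over $\mathcal X$ and over $t<1$, with bounds that may depend on $n$:

* it is bounded in $C^\beta$;
* its support stays away from the origin;
* its derivative along trajectories is bounded, by (4.4).

Since $u$ is bounded, each field is uniformly Hölder continuous in $(t,x)$. It therefore extends to $t=1$, and (X1) and (X3) persist there. We have defined a map
$$\mathcal F:\mathcal X\to\mathcal X,\qquad(B,A_0,\dots)\mapsto(\tilde B,\tilde A_0,\dots).$$
Its image is relatively compact, by the Arzelà–Ascoli theorem and a diagonal argument.

To see that $\mathcal F$ is continuous, take a convergent sequence in $\mathcal X$. The velocities converge uniformly, and each $\lambda_n$ converges. By (4.3), the flows and their inverses converge uniformly on compact subintervals of $[0,1)$. Hence the data (5.7) converge uniformly.

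By (4.4) and interpolation, the velocity gradients converge locally uniformly away from $x=0$. So the new stresses converge at every point with $t<1$ and $x\ne0$. By equicontinuity, they converge uniformly.

The Schauder–Tychonoff theorem [9, V.10.5] states that a continuous self-map of a nonempty compact convex subset of a locally convex space has a fixed point. Apply it to the closed convex hull of $\mathcal F(\mathcal X)$. We obtain an element of $\mathcal X$ with $\tilde B=B$ and $\tilde A_n=A_n$ for all $n$.

## 7. Proof of Theorem 1

Take this fixed point, and set $\alpha=\delta/4\le\beta$. Define
$$\rho=\rho_{\rm out}+\sum_n\rho_n,\qquad A=A_{\rm out}+\sum_nA_n .$$
With $\varrho=\sum_n\rho_n^{\rm in}$, the data are
$$\rho^{\rm in}=\bar\rho\,\zeta(\cdot/r_0)+\varrho,\qquad A^{\rm in}=\bar\rho\,\zeta(\cdot/r_0)I+\varrho\,Q .$$
Since $\sigma_n^{K-1}\le e^Ke^{-3\delta n/4}$, we have
$$\sum_n\sigma_n^{K-1}r_n^{-2\alpha}<\infty.\tag{7.1}$$

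### The data

On $X_{t_n}^{-1}(r_n\Omega)$, which has area $Cr_n^2$, (5.6) gives $|\nabla X_{t_n}|\le2\lambda_n$. Hence
$$\|\phi_n\|_{H^1}\le C\lambda_n,\qquad\|\phi_n\|_{H^2}\le C\lambda_nr_n^{-2}.$$
By interpolation and Lemma 4,
$$\|\rho_n^{\rm in}\|_{H^{1+\alpha}}\le CM_n\lambda_n^{-1}r_n^{-2\alpha}\le C\sigma_n^{K-1}r_n^{-2\alpha}.$$
So $\varrho\in H^{1+\alpha}$ by (7.1).

By (5.2) and (5.4), $\phi_n$ is supported in $0<|y|\le C_*r_n^{1/2}$. Thus $\varrho$ is smooth away from $0$, vanishes at $0$, and has arbitrarily small support.

For $y\ne0$, put $h_n=|X_{t_n}y|/r_n$. By (4.3), $h_{n+1}/h_n$ lies between $2e^{-C_*/N}$ and $2e^{C_*/N}$, hence in $[\frac32,3]$.

If $|y|\le r_0$, some $h_n$ lies in $[1,3]$, and then $\phi_n(y)>0$. If $|y|\ge r_0$, then $\zeta(y/r_0)=1$. So $\rho^{\rm in}>0$ away from the origin.

Also, $\phi_n(y)\neq0$ requires $h_n\in[\frac14,5]$. This holds for at most eight values of $n$. Since $M_n\lambda_n^{-2}\le\delta$, we get $0\le\varrho\le C\delta^2$ and
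$$0\le A^{\rm in}-\rho^{\rm in}I\le C\delta I .$$
Undoing the scaling proves part 1, for $\delta$ and $r_0$ small.

### The equations and the blow-up

We have $\mu_n(t)\le\sigma_n^{K-1}(1-t)^{-K}$. By (7.1), the series for $A$ and $\nabla u$ converge in $L^\infty(0,T';C^\alpha)$ for each $T'<1$. The series for $\rho$ converges uniformly.

The transport equations hold by linearity. Since $\mathcal S(\rho_{\rm out}I)=0$, equation (4.1) reads
$$u=\mathcal S(A-u\otimes u).$$
This is the momentum equation with $u(0)=0$.

The upper bounds in part 3 follow from (X1)–(X3), (3.3), (3.4) and (4.3). All summands of $A$ are positive semidefinite. Applying (5.8)–(5.10) to the last active index gives
$$\|A(t)\|_\infty\ge\|A_{\bar n}(t)\|_\infty\ge\frac{M_{\bar n}}C\ge\frac\delta{2C(1-t)} .$$
Finally, (4.7) and Lemma 4 give
$$\int_0^t\partial_1u_1(s,0)\,ds=\lim_{n\to\infty}\int_0^tS_n\ge K\log\frac1{1-t}-C_*\delta .$$
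This proves part 3.

### Sobolev regularity

From now on, constants may depend on the solution and on $T'<1$. The data lie in $H^{1+\alpha}\subset W^{1,q}$. The flow is bi-Lipschitz on $[0,T']$, so $\rho\in L^\infty_tW^{1,q}$.

For small $h>0$, define
$$[G]_h^q=h^{-2}\int_{|e|<h}\|G(\cdot+e)-G\|_{L^q}^q\,de .$$
A function $G\in L^q$ lies in $W^{1,q}$ if and only if $[G]_h=O(h)$, with comparable bounds.

The triangle inequality gives $[G]_{2h}\le2[G]_h$. Changing variables in the double integral then shows that composition with $X_t^{\pm1}$ increases $[G]_h$ by at most a constant factor.

Compare the stress equation along two trajectories. Since $A$ and $\nabla u$ are bounded on $[0,T']$, we get
$$[A(t)]_h^q\le Ch^q+C\int_0^t[\nabla u(s)]_h^q\,ds .$$
The operator $\nabla\mathcal S$ commutes with translations, and it is bounded on $L^q((0,t)\times\mathbb T^2)$ by maximal regularity. Since $u\otimes u$ is Lipschitz in $x$,
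$$\int_0^t[\nabla u]_h^q\,ds\le Ch^q+C\int_0^t[A]_h^q\,ds .$$
Gronwall's inequality gives $[A(t)]_h\le Ch$. Hence $A\in L^\infty_tW^{1,q}$ and $u\in L^q_tW^{2,q}$.

### Uniqueness and stability

Let $(u',\rho',A')$ be a bounded-stress solution on $[0,T']$. For use in Section 8, we allow an error $R\in L^2_{t,x}$. It enters the momentum equation as $\operatorname{div}R$ and the stress equation as $-aR$.

The differences $v=u'-u$, $\vartheta=\rho'-\rho$ and $Z=A'-A$ satisfy, with $D_t'=\partial_t+u'\cdot\nabla$,
$$
\begin{aligned}
D_t'v-\Delta v+\nabla(p'-p)&=-v\cdot\nabla u+\operatorname{div}(Z+R),\\
D_t'\vartheta&=-v\cdot\nabla\rho,\\
D_t'Z&=-v\cdot\nabla A+\nabla u\,Z+Z\nabla u^T+\nabla v\,A'+A'\nabla v^T-a(Z+R-\vartheta I).
\end{aligned}
$$
Since $q>2$, the Sobolev inequality gives
$$\|v\cdot\nabla A\|_{L^2}+\|v\cdot\nabla\rho\|_{L^2}\le C\|v\|_{H^1}.$$

The energy identity for $v$ is valid in two dimensions. The $L^2$ identities for $\vartheta$ and $Z$ follow from [8]: bounded solutions of a transport equation with divergence-free velocity in $L^2_tH^1$ and integrable source obey the chain rule.

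Put $\mathcal E=\|(v,\vartheta,Z)\|_{L^2}^2$. Absorbing every factor $\|\nabla v\|_{L^2}$ into the dissipation, we obtain
$$\frac{d\mathcal E}{dt}\le C\big(1+\|A'\|_{L^\infty_{t,x}}^2\big)\mathcal E+C\|R\|_{L^2}^2.\tag{7.2}$$
Here $C$ does not depend on the primed solution. With $R=0$ and equal data, (7.2) gives uniqueness. This completes part 2.

### The kinetic equation

Along any trajectory other than $x=0$, the concentration $\rho$ is a positive constant. The matrix $\Sigma=A/\rho$ is positive definite and solves
$$\dot\Sigma=\kappa\Sigma+\Sigma\kappa^T-a\Sigma+aI,\qquad\kappa=\nabla u .$$
Take the Fourier transform in $m$. The Hookean Fokker–Planck equation along the trajectory becomes
$$\partial_t\hat f=\big(\kappa^T\xi-\tfrac a2\xi\big)\cdot\nabla_\xi\hat f-\tfrac a2|\xi|^2\hat f .$$
The function $\hat f=\rho\,e^{-\xi\cdot\Sigma\xi/2}$ solves it. Setting $f=0$ at $x=0$ proves part 4. $\blacksquare$

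## 8. Proof of Corollary 2

We keep the normalization of Section 2. Suppose that $\|\tau^j\|_{L^\infty}\le M$ along a subsequence. The energy inequality then bounds $\nabla u^j$ in $L^2_{t,x}$.

Let $\rho^j$ and $A^j$ be the zeroth and second moments of $f^j$, and put
$$R^j=\tau^j-A^j=\int m\otimes m\,\frac{|m|^2}{b_j-|m|^2}\,f^j\,dm ,$$
with $R^j=0$ if $b_j=\infty$. Both $A^j$ and $R^j$ lie between $0$ and $\tau^j$.

Test (1.1) against $1$ and $m\otimes m$, using a cutoff in $m$ if $b_j=\infty$. This shows that $(u^j,\rho^j,A^j)$ is a bounded-stress solution with error $R^j$, in the sense of (7.2).

We claim that $R^j\to0$ in $L^2_{t,x}$. For finite $b_j$, let $Y^j=\int|m|^4f^j\,dm$. Testing against $|m|^4$ gives
$$(\partial_t+u^j\cdot\nabla)Y^j+2ab_j\operatorname{tr}R^j\le4|\nabla u^j|\,Y^j+8a\operatorname{tr}A^j .$$
Apply the chain rule [8] to $\log(1+Y^j)$ and integrate. This gives
$$\sup_t\int\log(1+Y^j)\,dx+2ab_j\iint\frac{\operatorname{tr}R^j}{1+Y^j}\,dx\,dt\le C .$$
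The first term shows that $\{Y^j>L\}$ has small measure for large $L$, uniformly in $j$. On its complement, the second term shows that $R^j\to0$ in $L^1$. So $R^j\to0$ in measure. Since $|R^j|\le M$, the claim follows.

By (7.2), $A^j\to A$ in $L^\infty(0,T';L^2)$ for every $T'<1$. Hence $|A|\le M$ on $(0,1)\times\mathbb T^2$. This contradicts part 3 of Theorem 1. $\blacksquare$
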